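\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{td}{Theorem-Definition}
\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\df}{def}

\begin{document}

\title{Shafarevich's theorem, with a uniform bound for the discriminant}
\author{Claude}
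\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Shafarevich, every finite solvable group $G$ is the Galois group of an extension $L/\Q$. We bound the discriminant of the smallest such field, uniformly in $G$. If $G$ has order $g$ and Fitting length $h$, then one can take $\log|d_L|\le g^{Ch\log g}$, which is quasi-polynomial in $g$. Under GRH one can take $\log|d_L|\le g^{Ch}$. Here $C$ is an absolute constant.

The main difficulty is at the prime $2$. We carry a degree three cohomological invariant through the construction, and show that a few small primes make it vanish after each step.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $G$ is a finite solvable group of order $g\ge2$ and Fitting length $h$, and $d_L$ is the discriminant of a number field $L$. All implied constants are absolute.

In 1937, Scholz \cite{Sc} and Reichardt \cite{Re} realized every $p$-group of odd order as a Galois group over $\Q$. They climb a central series, and after each step they use auxiliary primes to make all decomposition groups cyclic again. For $p=2$ this correction meets an obstruction. Shafarevich \cite{Sh} overcame it in 1954 and treated all solvable groups. A flaw concerning the prime $2$ was repaired later, and complete proofs are in \cite{SW} and \cite[IX.6]{NSW}.

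\begin{td}[Shafarevich]
There is a Galois extension $L/\Q$ with group $G$. We write $D(G)$ for the least value of $|d_L|$.
\end{td}

How large is $D(G)$? Minkowski's bound gives $\log D(G)\gg g$. For abelian groups an upper bound follows from Linnik's theorem, and Wang \cite{Wa} gave bounds for cyclic extensions with prescribed local behaviour. Beyond this, the quantitative results known to us either fix $G$ and count fields, as in \cite{KM}, or bound the number of ramified primes but not their size, as in \cite{Ra}. Neukirch's proof for groups of odd order \cite{Ne} is qualitative. So are the geometric proofs of Harpaz and Wittenberg for supersolvable groups \cite{HW} and of Demeio for solvable groups \cite{De}.

Shafarevich's own proof is poorly suited to the question. It realizes quotients of free operator groups and then shrinks them. The number of generators needed is raised to a power at each step of the central series, so the auxiliary fields are enormous. We know of no earlier bound for $D(G)$ stated uniformly for all solvable groups, or even for all $2$-groups.

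\begin{main}\label{M1}
There is an absolute constant $C$ such that
\[
\log D(G)\le g^{Ch\log g}.
\]
\end{main}

\begin{main}\label{M2}
Assume GRH for Dedekind zeta functions. There is an absolute constant $C$ such that
\[
\log D(G)\le g^{Ch}.
\]
\end{main}

\emph{Remark}: One has $h\ll\log\log 3g$ by \cite{Gl}. So $\log\log D(G)$, which is at least $\log g-O(1)$, is at most $(\log g)^{2+o(1)}$ unconditionally and $(\log g)^{1+o(1)}$ under GRH. For groups of bounded Fitting length, Theorem \ref{M2} is best possible apart from the value of the exponent.

\emph{Remark}: The fields we construct are totally real, are unramified at the primes dividing $2g$, and have cyclic decomposition groups. The proof does not assume Shafarevich's theorem.

The proof has an algebraic part and an analytic part. To a homomorphism $\rho:\Gal(\bar\Q/\Q)\to P$ satisfying Scholz's local conditions we attach a linear form $I(\cdot,\rho)$ on $H^3(P,\F_2)$. It is a variant of the arithmetic Chern--Simons invariant of \cite{Ki,CKKPY}. The obstruction at the next step is a value of this form. We therefore prove a stronger statement by induction: $\rho$ can be chosen so that the whole form vanishes.

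After a step with kernel $V$, the form depends quadratically on the class in $H^1(\Q,V)$ by which we twist. We compute this dependence, and show that the only classes whose invariant cannot be changed come from the previous step. Removing such an obstruction by studying its variation is also the idea of \cite{De}, where it is done for Brauer--Manin pairings and R\'edei symbols.

The analytic part produces many small primes at once, with all their mutual power residue symbols prescribed. The symbols between a prime and its own conjugates cannot be prescribed, and we fix them by the pigeonhole principle, as in \cite{Sh} and \cite{KLR}. The mutual symbols are then handled by a bilinear estimate of the kind used in \cite{FIMR}. In this way each chief factor costs only $O(1)$ successive choices of primes.

Section \ref{S2} collects the tools and states the analytic result. Section \ref{S3} contains the stronger statement, its proof, and the deduction of Theorems \ref{M1} and \ref{M2}. The analytic result is proved in Section \ref{S4}.

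\section{Preliminaries}\label{S2}

Let $\Gamma=\Gal(\bar\Q/\Q)$. We write $\Gamma_\nu$ for a decomposition group at a place $\nu$, $\Gamma_M$ for the subgroup fixing a field $M$, and $\Gamma_S$ for the largest quotient unramified outside $S$. Put $\|S\|=\sum_{q\in S}\log q$, the sum being over finite primes. Cochains are continuous and normalized. A quantity is \emph{polynomial} if it is at most $g^{O(1)}$. For a prime $p\mid g$, let $n_p$ be the least power of $p$ with $n_p\ge2g^2$.

In this section we fix a prime $p\mid g$ and the following data:
\begin{itemize}
\item a solvable Galois extension $M/\Q$ containing $\mu_{2n_p}$, with group $\Delta$;
\item a field $F\supset M$, Galois over $\Q$ and of polynomial degree, with $p\nmid[F:M]$;
\item a finite set $S$ containing $\infty$, the primes dividing $2g$, and the primes ramified in $F$.
\end{itemize}
Let $M_S$ be the maximal elementary abelian $p$-extension of $M$ unramified outside $S$, and put $\cA_S=\Gal(M_S/M)$. We identify $\mu_p$ with $\F_p$ by a generator $\zeta$, and write $\omega:\Delta\to\F_p^\times$ for the cyclotomic character.

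A prime $q$ is \emph{split} if it splits completely in $F$. We always equip it with a prime $\fq\mid q$ of $M$, a decomposition group $\Gamma_q\subset\Gamma_M$ at $\fq$, a Frobenius lift $\Fr_q$, and an inertia element $\tau_q$ which multiplies $q^{1/p}$ by $\zeta$.

\subsection{Duality}

For a finite $\F_p[\Delta]$-module $V$ put $V^\vee=\Hom(V,\mu_p)$, and let $\Delta_V$ be the image of $\Delta$ in $\mathrm{GL}(V)$. If $p=2$, then $V^\vee=V^*$, and $H^2(V,\F_2)=S^2V^*$ is the space of quadratic forms. The polarization map $\pol$ sends it onto the alternating forms. Its kernel consists of the squares of linear forms, and is isomorphic to $V^*$.

\begin{lemma}\label{simple}
Let $V$ be simple.
\begin{enumerate}
\item A class in $H^1(\Delta,V)$ which is trivial on every cyclic subgroup is zero. A class in $H^2(\Gamma,V)$ which is trivial at every place is zero.
\item Let $p=2$, and let $\psi$ be an invariant alternating form on $V$. Then $\psi=\pol Q$ for an invariant $Q$ which extends to a class $\tilde Q\in H^2(V\rtimes\Delta_V,\F_2)$ vanishing on $\Delta_V$.
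\end{enumerate}
\end{lemma}

\begin{proof}
If $\Delta_V\ne1$, a minimal normal subgroup of $\Delta_V$ has order prime to $p$ and fixes no nonzero vector. Then $V$ and its linear dual have no $\Delta_V$-cohomology. In every case $H^1(\Delta_V,V)=0$.

A class in $H^1$ which is trivial on all cyclic subgroups vanishes on the kernel of the action, so it is zero. The same holds for $V^\vee$. Chebotarev's theorem and Poitou--Tate duality then give the assertion on $H^2$.

In (2) we may assume $\Delta_V\neq1$, since otherwise $\psi=0$. An invariant $Q$ exists because $H^1(\Delta_V,V^*)=0$. It extends because $H^2(\Delta_V,V^*)=0$ and the extension splits. Finally, subtract from the extended class the inflation of its restriction to $\Delta_V$.
\end{proof}

Put $Y_S=H^1(\Gamma_S,V^\vee)$ and
\[
\cA_S^0=\{\gamma\in\cA_S:\ y(\gamma)=0\text{ for all }y\in Y_S\}.
\]

\begin{lemma}\label{PT}
\begin{enumerate}
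\item Let $q\notin S$ be split with $\Fr_q\in\cA^0_S$, and let $v\in V$. There is $x\in H^1(\Gamma,V)$, trivial at $S$ and unramified outside $S\cup\{q\}$, with $x(\tau_q)=v$.
\item Let $\epsilon_\nu\in H^1(\Gamma_\nu,V)$ be given for all $\nu$, almost all zero. Suppose that
\[
\lambda(y)=\sum_\nu\inv_\nu(y\cup\epsilon_\nu)\qquad(y\in Y_S)
\]
vanishes on $H^1(\Delta,V^\vee)$. Then there are $\dim V$ elements of $\cA_S$ with the following property. If $T$ consists of distinct split primes outside $S$ with these Frobenius elements, there is $x\in H^1(\Gamma,V)$ such that $x_\nu-\epsilon_\nu$ is zero for $\nu\in S$ and unramified for $\nu\notin S\cup T$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Poitou--Tate duality \cite[VIII.6]{NSW}, the sequence
\[
H^1(\Gamma,V)\to\bigoplus_{\nu\in S}H^1(\Gamma_\nu,V)\oplus\bigoplus_{\nu\notin S}H^1(\Gamma_\nu,V)/H^1_{\rm nr}\to Y_S^*
\]
is exact. At a split $q\notin S$, a local class with value $v$ on $\tau_q$ maps to $y\mapsto\pm\langle y(\Fr_q),v\rangle$, with a universal sign. This gives (1).

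The kernel of $Y_S\to\Hom(\cA_S,V^\vee)$ is $H^1(\Delta,V^\vee)$. So in (2), $\lambda$ is given by a tensor $\sum\gamma_j\otimes v_j\in\cA_S\otimes V$, where $(v_j)$ is a basis of $V$. Local classes at primes with Frobenius $\gamma_j$ cancel it.
\end{proof}

Let $p=2$, and let $V$ and $\psi$ be as in Lemma \ref{simple}(2). For a homomorphism $f:\Gamma_M\to V$ and a finite set $T$ of split primes, define the \emph{defect}
\[
\df_\psi(f,T)=\sum_{q\in T}\psi\bigl(f(\tau_q),f(\Fr_q)\bigr).
\]

\begin{lemma}\label{defect}
Let $x:\Gamma\to V$ be a cocycle whose class is trivial at $S\setminus T$ and unramified outside $S\cup T$. Then $\df_\psi(x,T)=0$.
\end{lemma}

\begin{proof}
Pull $\tilde Q$ back along the homomorphism $\Gamma\to V\rtimes\Delta_V$ defined by $x$. The resulting Brauer class has invariant zero outside $T$. At $q\in T$ its invariant is $\psi(x(\tau_q),x(\Fr_q))$, because $q\equiv1\pmod 4$. The invariants sum to zero.
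\end{proof}

\subsection{Prime elements}

A \emph{type} is a family $u=(u_\fp)$ of local units modulo $p$-th powers, indexed by the finite primes $\fp$ of $M$ above $S$, with $u_\fp=1$ for $\fp\mid p$. A \emph{prime element} of type $u$ is a class $\pi\in M^\times/M^{\times p}$ with these local components, whose divisor modulo $p$ is a single prime $\fq$ above a split prime $q\notin S$. By class field theory, $\fq$ admits such a $\pi$ exactly when its Frobenius in $\cA_S$ is the inverse of the Artin symbol of $u$.

Write $[\alpha/\fp]\in\F_p$ for the $p$-th power residue symbol. For prime elements $\pi,\pi'$ and $\sigma\in\Delta$ with $\sigma\fq\ne\fq'$, put
\[
\lk(\pi,\pi';\sigma)=[\pi/\sigma^{-1}\fq'].
\]
The Hilbert symbols of $\sigma\pi$ and $\pi'$ are trivial above $S$. So the reciprocity law gives
\begin{equation}\label{recip}
\lk(\pi',\pi;\sigma^{-1})=[\sigma\pi/\fq']=\omega(\sigma)\lk(\pi,\pi';\sigma).
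\end{equation}
The vector $(\lk(\pi,\pi;\sigma))_{\sigma\ne1}$ is the \emph{spin} of $\pi$.

Let $k_\pi:\Gamma_M\to\F_p$ be the Kummer character. For $v\in V$, fix a cocycle $x_{\pi,v}:\Gamma\to V$ representing the corestriction of $k_\pi v$. Then
\begin{equation}\label{cor}
x_{\pi,v}(\gamma)=\sum_{\sigma\in\Delta}k_\pi(\sigma^{-1}\gamma\sigma)\,\sigma v\qquad(\gamma\in\Gamma_M).
\end{equation}
Its class is unramified outside $S\cup\{q\}$, and is trivial at each place of $S$ above which $u$ is trivial. For $q'\ne q$ we have
\[
x_{\pi,v}(\tau_q)=v,\qquad x_{\pi,v}(\Fr_{q'})=\sum_\sigma\lk(\pi,\pi';\sigma)\,\sigma v .
\]
Modulo $\F_pv$, the same sum with $\pi'=\pi$ and $\sigma\ne1$ gives $x_{\pi,v}(\Fr_q)$.

\subsection{Cohomology in degree three}

Let $U$ be a normal subgroup of a finite group $P$, and let $R$ be a $P/U$-module. The relative group $H^3(P,U;R)$ is computed with cochains vanishing on $U$. There is an exact sequence
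\[
H^2(P,R)\to H^2(U,R)\xrightarrow{\ \partial\ }H^3(P,U;R)\to H^3(P,R)\to H^3(U,R).
\]

\begin{lemma}\label{symbols}
A class $\beta\in H^3(P,U;R)$ has a \emph{first symbol} in $Z^1(P/U,H^2(U,R))$. If this vanishes, $\beta$ has a \emph{second symbol} in $H^2(P/U,H^1(U,R))$. If both vanish, $\beta$ is inflated from $P/U$. The symbols are additive, natural in $(P,U)$ and $R$, and compatible with cup products. The first symbol of $\partial Q$ is the coboundary of $Q$, up to sign.
\end{lemma}

\begin{proof}
Use the Serre spectral sequence of $BP\to B(P/U)$ relative to the base point, with $E_2^{s,t}=H^s(B(P/U),\mathrm{pt};H^t(U,R))$. The column $s=0$ vanishes, and the column $s=1$ consists of the groups of $1$-cocycles. So no differential enters $E^{1,2}$ or $E^{2,1}$.
\end{proof}

The next lemma uses the coaction of a central subgroup, as in \cite{BH}.

\begin{lemma}\label{cubic}
Let $V$ be a central elementary abelian subgroup of a $2$-group $N$, contained in the Frattini subgroup $\Phi(N)$. Then $H^3(N,\F_2)\to H^3(V,\F_2)$ is zero.
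\end{lemma}

\begin{proof}
Let the cubic polynomial $f$ be the restriction of a class $b$. Pull $b$ back along the multiplication $V\times N\to N$. Its K\"unneth component in $H^2(V)\otimes H^1(N)$ restricts to zero on $V\times V$, because $V\subset\Phi(N)$. In coordinates $z_i$, this restriction is $\sum_i(\partial f/\partial z_i)\otimes z_i$. Hence $f=3f=\sum_i z_i\,\partial f/\partial z_i=0$.
\end{proof}

\subsection{Estimates}

If $L/\Q$ is Galois of degree $m$ and unramified outside $S$, then by \cite[\S1]{Se}
\begin{equation}\label{disc}
\log|d_L|\le m(\|S\|+\log m).
\end{equation}

Let $A$ be a large constant. We define a number $X$ in one of two ways, and call the primes up to $X$ \emph{small}.
\begin{itemize}
\item[(U)] $\log X=g^A\|S\|$.
\item[(R)] GRH holds and $\log X=g^A\|S_0\|$. Here $p\in S_0\subset S$, the set $S\setminus S_0$ consists of polynomially many primes up to $X$, and $M$ is a $p$-extension of $K(\mu_p)$ for some Galois $K/\Q$ unramified outside $S_0$.
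\end{itemize}

\begin{theorem}\label{supply}
In either case the following hold, if $A$ is large enough in terms of the exponents implicit in the hypotheses.
\begin{enumerate}
\item Every conjugacy class of $\Delta$ is the Frobenius class of a small prime unramified in $M$. Any polynomially many elements of $\cA_S$ are the Frobenius elements of distinct small split primes outside $S$.
\item Let $u_1,\dots,u_r$ be polynomially many types, and colour the prime elements with $\exp(g^{O(1)})$ colours. One can assign a colour to each type so that the following holds. For any $a_{jk}(\sigma)\in\F_p$ $(j<k,\ \sigma\in\Delta)$ there are prime elements $\pi_j$ of type $u_j$ and of the assigned colour, above distinct small primes, with
\[
\lk(\pi_j,\pi_k;\sigma)=a_{jk}(\sigma).
\]
\end{enumerate}
\end{theorem}

This is proved in Section \ref{S4}. In our applications the implicit exponents are absolute and independent of $A$. A \emph{round} is the operation of adjoining polynomially many small primes to $S$.

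\section{A Stronger Statement and Its Proof}\label{S3}

\subsection{The stronger statement}

A homomorphism $\rho:\Gamma\to P$ to a finite group is \emph{Scholz} if it is trivial at $\infty$, is unramified at the primes dividing $2g$, and at each ramified prime $q$ is given in the form
\[
\rho|_{\Gamma_q}=t^{\chi_q}.
\]
Here, for some $p\mid g$ with $q\equiv1\pmod{2n_p}$, the character $\chi_q:\Gamma_q\to\Z/n_p$ is surjective on inertia, and $t$ has $p$-power order at most $g^2$. The characters $\chi_q$ are part of the data and are called the \emph{framing}. If $q\equiv1\pmod{2n_p}$ is ramified and $\rho(\Gamma_q)$ has order $p$, then such a $\chi_q$ exists.

At every place $\nu$, the map $\rho|_{\Gamma_\nu}$ factors through a quotient $C_\nu$ of $\Gamma_\nu$. This is $\Z/n_p$ at a ramified prime, $\hat\Z$ at an unramified prime, and trivial at $\infty$.

Let $\alpha$ be a cocycle representing $b\in H^3(P,\F_2)$. Since $H^3(\Gamma,\F_2)\cong H^3(\Gamma_\infty,\F_2)$, we have $\rho^*\alpha=d\xi$ for a $2$-cochain $\xi$ on $\Gamma$. The pullback of $\alpha$ to $C_\nu$ is also a coboundary $d\xi_\nu$. For $C_\nu=\Z/n_2$, this holds because inflation from $\Z/(n_2/2)$ kills mod $2$ cohomology in degrees at least $2$. Define
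\[
I(b,\rho)=\sum_\nu\inv_\nu(\xi-\xi_\nu)\in\tfrac12\Z/\Z=\F_2 .
\]
Almost all terms vanish, since $\xi$ is unramified almost everywhere. The value does not depend on the choices:
\begin{itemize}
\item Changing $\xi$ has no effect, by Brauer reciprocity. For the same reason $\xi$ may be taken with values in $\mu_4\supset\F_2$.
\item The map $H^2(C_\nu,\F_2)\to H^2(\Gamma_\nu,\F_2)$ is zero, so changing $\xi_\nu$ has no effect. For $C_\nu=\Z/n_2$, this holds because $\chi_q$ lifts to $\Z/2n_2$.
\item Conjugation is homotopic to the identity by an operator $\hbar$ commuting with pullback. It changes $\xi$ by $d\hbar\xi+\rho^*\hbar\alpha$, and the second term can be added to $\xi_\nu$. So each local term is independent of the decomposition group.
\end{itemize}
Thus $I(\cdot,\rho)$ is a linear form on $H^3(P,\F_2)$. For $f:P\to P'$ we have $I(f^*b,\rho)=I(b,f\rho)$.

We also need a relative version. Let $U\triangleleft P$, and let $T$ be a finite set of primes, with fixed decomposition groups, such that $\rho(\Gamma_q)\subset U$ for $q\in T$. Assume that $\rho$ is Scholz outside $T$. For $\beta\in H^3(P,U;\F_2)$ define $I_T(\beta,\rho)$ by the same formula, with $\alpha$ vanishing on $U$ and $\xi_q=0$ for $q\in T$. This is natural for maps of pairs. Unramified primes may be removed from $T$. If $\rho$ is also Scholz at $T$, then $I_T(\beta,\rho)=I(b,\rho)$, where $b$ is the image of $\beta$ in $H^3(P,\F_2)$.

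\begin{theorem}\label{variant}
Let $p\mid g$, and let a solvable group $H$ act on a $p$-group $N\neq1$, both of order at most $g$. Let $\rho_0:\Gamma\to H$ be surjective and Scholz, with $I(\cdot,\rho_0)=0$ and fixed field $K$. Let $F_0\supset K$ be Galois over $\Q$, of degree at most $g^2$, with $p\nmid[F_0:K]$. Let $S$ contain $\infty$, the primes dividing $2g$, and the primes ramified in $F_0$.

Then in $O(\log|N|)$ rounds one obtains a surjective Scholz lift $\rho:\Gamma\to N\rtimes H$ of $\rho_0$ with $I(\cdot,\rho)=0$, such that:
\begin{enumerate}
\item at the primes ramified in $K$, the framing is that of $\rho_0$;
\item $\rho$ is trivial at each odd prime of the original $S$ at which $\rho_0$ is trivial;
\item the newly ramified primes are among the adjoined primes, and split completely in $F_0$.
\end{enumerate}
\end{theorem}

\subsection{The main arguments}

We first lift to $(N/\Phi(N))\rtimes H$. We then descend through $\Phi(N)$ along a chief series of $N\rtimes H$.

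At each stage we have a surjective Scholz homomorphism $\bar\rho:\Gamma\to\bar P$ with $I(\cdot,\bar\rho)=0$. Let $M$ be its fixed field with $\mu_{2n_p}$ adjoined, and let $F=F_0M$. Since $\bar\rho$ is unramified at $p$,
\[
\Delta=\bar P\times Z,\qquad Z=\Gal(\Q(\mu_{2n_p})/\Q).
\]
If $p$ is odd, mod $2$ cohomology does not change from one stage to the next. In that case every Scholz lift with compatible framing has vanishing invariant.

\begin{proposition}\label{top}
The lift to $W\rtimes H$, where $W=N/\Phi(N)$, can be found in one round.
\end{proposition}

\begin{proof}
Let $r=3g^6+1$. For each $1\le j\le r$ and each vector $w$ of a basis of $W$, choose two prime elements $\pi,\pi'$ of trivial type. By Theorem \ref{supply}(2) we can arrange that they all have the same spin $s$, that $\lk(\pi,\pi';\sigma)=s(\sigma)$ for $\sigma\ne1$ within each pair, and that all symbols between different pairs vanish. By \eqref{recip}, also $\lk(\pi',\pi;\sigma)=s(\sigma)$.

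At its two primes, $x_{\pi,w}-x_{\pi',w}$ therefore has local image $\F_pw$. It is trivial at $S$ and at all the other chosen primes. Let $x_j$ be the sum of these cocycles over the basis. Then
\[
\Psi=(x_1,\dots,x_r,\rho_0):\Gamma\to W^r\rtimes H
\]
is Scholz. For $J\subset\{1,\dots,r\}$, let $s_J:W^r\rtimes H\to W\rtimes H$ add the coordinates in $J$. If $J\neq\emptyset$, then $s_J\Psi$ is surjective. For odd $p$ we are done.

Let $p=2$ and $b\in H^3(W\rtimes H,\F_2)$. Let $o_j$ be the endomorphism of $W^r\rtimes H$ which kills the $j$-th coordinate. Put
\[
b_J=\prod_{j\in J}(1-o_j^*)\,s_J^*b,\qquad\text{so that}\qquad s_J^*b=\sum_{J'\subset J}b_{J'}.
\]
If $|J|\ge4$, the idempotent $\prod_{j\in J}(1-o_j^*)$ kills $H^t(W^r,\F_2)$ for $t\le3$. By the Hochschild--Serre spectral sequence it is nilpotent on $H^3(W^r\rtimes H,\F_2)$, hence zero.

So $I(b,s_J\Psi)$ is a polynomial of degree at most $3$ in the indicator vector of $J$. It vanishes at $J=\emptyset$, because $I(\cdot,\rho_0)=0$. Since $\dim H^3(W\rtimes H,\F_2)\le g^6$, the Chevalley--Warning theorem gives a nonempty $J$ for which all these polynomials vanish. (This is Shafarevich's shrinking, used here only for an abelian kernel.)
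\end{proof}

For the rest of this subsection, replace $N$ by the quotient being treated. Thus $P=N\rtimes H$ and $\bar P=P/V$, where $V\subset\Phi(N)$ is a minimal normal subgroup of $P$. It is central in $N$, and every lift $\rho:\Gamma\to P$ of $\bar\rho$ is surjective. We write $x\rho$ for the twist of $\rho$ by a cocycle $x:\Gamma\to V$.

Fix a normalized section of $P\to\bar P$. Let $c:P\to V$ be the resulting coordinate, so that $c(vt)=v+c(t)$. Put $e=dc$, which is a $2$-cocycle on $\bar P$.

If a lift $\rho$ is unramified outside $S$, then
\begin{equation}\label{onto}
\rho(\cA_S^0)=V.
\end{equation}
Indeed, the group $\Gamma'=\Gamma_{K(\mu_{2n_p})}$ acts trivially on $V^\vee$ and maps onto $N$. So the closure of $\Gamma'^p[\Gamma',\Gamma']$ is killed by $Y_S$ and maps onto $\Phi(N)\supset V$.

\begin{lemma}\label{LA}
Let $p=2$, and let $(v_j)$ be a list of vectors which contains one basis of $V$ followed by another. Let $\vartheta$ be a $1$-cocycle of $\Delta$ with values in the alternating forms on $V$. Let $\ell_j\in V^*$ satisfy $\ell_j(v_j)=0$ and
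\[
\ell_k(\sigma v_j)+\ell_j(\sigma^{-1}v_k)=\vartheta(\sigma)(\sigma v_j,v_k)\qquad(j<k,\ \sigma\in\Delta).
\]
Then there is an alternating form $\psi$ with $\ell_j=\psi(v_j,\cdot)$ for all $j$, and $\vartheta(\sigma)=\sigma\psi+\psi$.
\end{lemma}

\begin{proof}
Taking $\sigma=1$ gives $\ell_k(v_j)=\ell_j(v_k)$ for all $j,k$. Define $\psi$ by $\psi(v_j,\cdot)=\ell_j$ on the first basis. It is alternating, and by symmetry the same formula holds for every $j$. Now let $v_j$ run through the first basis and $v_k$ through the second.
\end{proof}

\begin{lemma}\label{close}
Let $\rho$ be a lift of $\bar\rho$ to $P$ or to $V\rtimes\bar P$, unramified outside $S$. Let $T\subset S$ be a set of split primes. If $p=2$, assume that $\df_\psi(\rho,T)=0$ for all invariant alternating $\psi$.

In one round, adjoining a set $T'$ of split primes, one obtains a cocycle $x$ such that:
\begin{enumerate}
\item $x$ is trivial at $S\setminus T$, and unramified at $T$ and outside $S\cup T'$;
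\item $(x\rho)(\Gamma_q)$ has order at most $p$ for all $q\in T\cup T'$;
\item the primes of $T'$ split completely in $M_{S\setminus T}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a list $(v_j)$ consisting of a vector $v_0\neq0$ and two bases. We look for $x=\sum x_{\pi_j,v_j}$, with $\pi_j$ of trivial type for $j\ne0$. The conjugates of $v_0$ span $V$. So by \eqref{cor} we can choose the type of $\pi_0$, trivial outside $T$, so that $x(\Fr_q)=-\rho(\Fr_q)$ for $q\in T$. This gives (1), (3), and (2) at $T$.

Colour prime elements by their spin and apply Theorem \ref{supply}(2). Let $q_k$ be the prime below $\pi_k$, and let $w_k\in V/\F_pv_k$ be the value of $x\rho$ on $\Fr_{q_k}$. We need all $w_k=0$. The type of $\pi_k$ determines $\rho(\Fr_{q_k})$, so the $w_k$ are affine functions of the freely prescribable $a_{jk}(\sigma)$. By \eqref{recip}, the coefficient of $a_{jk}(\sigma)$ is $\sigma v_j$ in $w_k$ and $\omega(\sigma)\sigma^{-1}v_k$ in $w_j$.

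The system is solvable provided that every combination $\sum\ell_k(w_k)$ which is independent of $a$ is zero. Here $\ell_k$ is a linear form on $V/\F_pv_k$, and independence means
\[
\ell_k(\sigma v_j)+\omega(\sigma)\ell_j(\sigma^{-1}v_k)=0\qquad(j<k,\ \sigma\in\Delta).
\]
For odd $p$, compare $\sigma=1$ with complex conjugation, which acts trivially on $V$. We get $\ell_k=0$ for all $k$.

For $p=2$, Lemma \ref{LA} gives $\ell_k=\psi(v_k,\cdot)$ with $\psi$ invariant and alternating. For any actual choice of the $\pi_j$, the combination equals
\[
\df_\psi(x\rho,T\cup T')=\df_\psi(\rho,T)+\df_\psi(x,T\cup T')+\sum_{q\in T\cup T'}\inv_q\psi(\rho\cup x).
\]
The first term vanishes by hypothesis, and the second by Lemma \ref{defect}. By \eqref{cor}, the contribution of $x_{\pi_j,v_j}$ to the third term is the sum of the invariants of $\psi(\rho,v_j)\cup k_{\pi_j}\in H^2(\Gamma_M,\F_2)$ at the primes of $M$ above $T\cup T'$. All other invariants of this class vanish, so the sum is zero.
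\end{proof}

\begin{proposition}\label{lift}
In three rounds one obtains a Scholz lift $\rho:\Gamma\to P$ of $\bar\rho$.
\end{proposition}

\begin{proof}
(Step 1) At each place choose a local lift $\rho_\nu$ factoring through $C_\nu$. At a ramified prime, lift $t$ to an element whose order is a power of the same prime. Choose $\rho_\nu$ trivial at the odd primes of $S$ where $\bar\rho$ is trivial. By Lemma \ref{simple}(1) there is a global lift $\rho'$, and we may assume $\rho_\nu=\rho'|_{\Gamma_\nu}$ for almost all $\nu$. Put
\[
c'=c\circ\rho',\qquad c_\nu=c\circ\rho_\nu,\qquad\epsilon_\nu=c_\nu-c'.
\]
We arrange that the form $\lambda$ of Lemma \ref{PT} vanishes on $H^1(\Delta,V^\vee)$. For odd $p$ this group is zero, since complex conjugation is central in $\Delta$ and acts on $V^\vee$ by $-1$.

Let $p=2$. For $y\in H^1(\bar P,V^*)$, the choices $\xi=y\cup c'$ and $\xi_\nu=y\cup c_\nu$ show that
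\[
\lambda(y)=I(y\cup e,\bar\rho)=0.
\]
If $V\ne\F_2$, there are no other classes. If $V=\F_2$, there remain the characters of $\Q(\sqrt2)$ and $\Q(i)$. Changing the unramified lift at $2$ changes $\lambda$ on the first, so we can make that value zero.

Let $\iota$ be the character of $\Q(i)$. Identify $\mu_4$ with $\Z/4$, so that its differential is $d'=d+2\iota\,\cup$, where $d$ refers to the trivial action. Denote lifts to $\{0,1\}\subset\Z/4$ by a tilde. Then $d\tilde e=2\alpha$ for a mod $2$ cocycle $\alpha$, and $d\tilde c_\nu=\tilde e+2\xi_\nu$ with $d\xi_\nu=\alpha$. The cochain $\xi=\tilde e+2\iota\cup c'$ satisfies
\[
d'\xi=2\alpha,\qquad \xi-2\xi_\nu=d'\tilde c_\nu+2\iota\cup\epsilon_\nu .
\]
Hence $\lambda(\iota)=I([\alpha],\bar\rho)=0$.

Now Lemma \ref{PT}(2) and Theorem \ref{supply}(1) give a lift $\rho$ which is $V$-conjugate to $\rho_\nu$ at each $\nu\in S$. It is unramified outside $S$ and a set $T$ of $\dim V$ small split primes. Adjoin $T$ to $S$.

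(Step 2) For $p=2$ we remove the defect. Write
\[
\sum_{q\in T}\rho(\tau_q)\otimes\rho(\Fr_q)=\sum_j v_j\otimes w_j
\]
with $(v_j)$ a basis. By \eqref{onto} there are small split primes $q_j$ with $\Fr_{q_j}\in\cA_S^0$ and $\rho(\Fr_{q_j})=w_j$. Lemma \ref{PT}(1) gives a cocycle $x$, trivial at $S$ and otherwise ramified only at the $q_j$, with $x(\tau_{q_j})=v_j$. By Lemma \ref{defect}, the defect of $x\rho$ on $T\cup\{q_j\}$ is
\[
\df_\psi(\rho,T)+\sum_j\psi(v_j,w_j)=0.
\]
Replace $\rho$ by $x\rho$, and adjoin the $q_j$ to $T$ and $S$.

(Step 3) Apply Lemma \ref{close}.
\end{proof}

\begin{proposition}\label{kill}
Let $p=2$, and let $\rho$ be a Scholz lift as above, unramified outside $S$. In five rounds one obtains a cocycle $x$, trivial at $S$ and otherwise ramified only at adjoined split primes, such that $x\rho$ is Scholz and $I(\cdot,x\rho)=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{cubic}, every class in $H^3(P,\F_2)$ comes from some $\beta\in H^3(P,V;\F_2)$. Let $\vartheta_\beta$ be the polarization of the first symbol of $\beta$. It is a $1$-cocycle of $\bar P$ with values in the alternating forms. Put
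\[
\cL=\{\beta:\vartheta_\beta=0\}.
\]
In Steps 1--3 we make the invariant vanish on $\cL$. Steps 4--5 treat the remaining classes.

Let $m,\mathrm{pr}:V\rtimes P\to P$ be the multiplication and the projection, and put
\[
\delta\beta=m^*\beta-\mathrm{pr}^*\beta\in H^3(V\rtimes P,V\times V;\F_2).
\]
Let $\mathbf x:V\rtimes P\to V$ be the tautological cocycle. Suppose that $x$ is trivial at $S$ and unramified outside $S\cup T$, where $T$ consists of split primes outside $S$. Then
\begin{equation}\label{var}
I_T(\beta,x\rho)-I(\beta,\rho)=I_T(\delta\beta,(x,\rho)).
\end{equation}

(Step 1) \emph{The cochain attached to $\beta\in\cL$.} Put $P^+=P\times Z$, so that $P^+/V=\Delta$. The first symbol of $\beta$ takes values in the squares of linear forms, and these die in $H^2(V,\mu_4)$. So the image of $\beta$ in $H^3(P^+,V;\mu_4)$ has a second symbol $\eta\in H^2(\Delta,V^*)$. We claim that
\begin{equation}\label{lin}
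\delta\beta=\eta\cup\mathbf x\qquad\text{in }H^3(V\rtimes P^+,V\times V;\mu_4).
\end{equation}
Both sides have first symbol zero and second symbol $(\eta,0)$. Their difference is therefore inflated from $\Delta$, and so is pulled back along $\mathrm{pr}$. It restricts to zero on $P^+$, so it is zero.

Next, $\eta$ is trivial at every place $\nu$. For $v\in V^{\Gamma_\nu}$, consider the homomorphism $\hat\Z\times\Gamma_\nu\to V\rtimes P^+$ which sends $1\in\hat\Z$ to $v$. The pullback of $\delta\beta$ is zero, since it vanishes on $\hat\Z\times C_\nu$ by the K\"unneth formula and the argument which gave $\xi_\nu$. By \eqref{lin}, $\langle\eta,v\rangle$ vanishes in $H^2(\Gamma_\nu,\mu_4)$, hence in $H^2(\Gamma_\nu,\mu_2)$. Local duality gives $\eta_\nu=0$. By Lemma \ref{simple}(1), a cocycle representing $\eta$ equals $dz$ for a cochain $z:\Gamma\to V^*$.

We now control the ramification of $z$. Adjoin to $S$ small primes representing all conjugacy classes of $\Delta$. By Lemma \ref{simple}(1), $H^1(\Delta,V)$ then injects into $\bigoplus_{\nu\in S}H^1(\Gamma_\nu,V)$. For $\nu\notin S$, let $\epsilon_\nu$ be the difference between $z$ and an unramified local primitive of $\eta$, taken to be $z$ itself at almost all places. By local duality we can choose the $\epsilon_\nu$ for $\nu\in S$ so that Lemma \ref{PT}(2) applies to $V^*$. After one more round we may thus assume that $z$ is unramified outside $S$.

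Do this simultaneously for a basis of $\cL$, and extend linearly to get $\beta\mapsto z_\beta$. Since $\eta$ is normalized, $z_\beta$ restricts to a $\Delta$-equivariant homomorphism $\cA_S\to V^*$.

(Step 2) \emph{For $\beta\in\cL$, and $x$ as in \eqref{var} and ramified at some prime of $T$,}
\begin{equation}\label{F1}
I_T(\beta,x\rho)-I(\beta,\rho)=\sum_{q\in T}\langle z_\beta(\Fr_q),x(\tau_q)\rangle .
\end{equation}
Represent $\beta$ by $\alpha$. By \eqref{lin}, $m^*\alpha-\mathrm{pr}^*\alpha=\eta\cup\mathbf x+d\kappa$ for a $\mu_4$-valued cochain $\kappa$ vanishing on $V\times V$. The restriction of $\kappa$ to $P^+$ is a cocycle. Subtracting its pullback, we may assume that $\kappa$ also vanishes on $P^+$.

Compute the right side of \eqref{var} with $\xi=z_\beta\cup x+\kappa$. As $V$ is simple and $x$ is ramified at a prime of $T$, the cocycle $x$ maps the kernel of $\Gamma\to P^+$ onto $V$. So at each place of $S$ we can choose a decomposition group on which $x$ vanishes identically, and the local term is zero. Outside $S\cup T$ everything is unramified. At $q\in T$ the local term is $\inv_q(z_\beta\cup x)$. This proves \eqref{F1}.

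(Step 3) \emph{Making the invariant vanish on $\cL$.} Consider the linear forms
\begin{equation}\label{moves}
\beta\mapsto\langle z_\beta(\gamma),v\rangle\qquad(\gamma\in\cA_S^0,\ v\in V\setminus\{0\},\ \rho(\gamma)\in\F_2v).
\end{equation}
Suppose that they all vanish at $\beta$. We show that the image $b\in H^3(P,\F_2)$ of $\beta$ is inflated from $\bar P$.

The homomorphism $z_\beta$ vanishes on $\cA_S^0\cap\ker\rho$. The quotient of $\cA_S$ by this subgroup embeds, by means of $Y_S$ and $\rho$, in a semisimple module $(V^*)^s\oplus V$. Hence on $\Gamma_M$ we have $z_\beta=y+\varphi\circ\rho$, with $y\in Y_S$ and $\varphi\in\Hom_\Delta(V,V^*)$. By \eqref{onto} and \eqref{moves}, $\langle\varphi v,v\rangle=0$ for all $v$, so $\varphi$ is an invariant alternating form.

The cochain $z_\beta-y-\varphi\circ c\circ\rho$ vanishes on $\Gamma_M$ and has coboundary $\eta-\varphi_*e$. It therefore factors through $\Delta$, and $\eta=\varphi_*e$ in $H^2(\Delta,V^*)$.

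Take $Q$ with $\pol Q=\varphi$, as in Lemma \ref{simple}(2). Then $\partial Q$ has first symbol zero. On $V\times V$ we have $m^*Q-\mathrm{pr}^*Q=Q(\mathbf x)+\varphi(c)\cup\mathbf x$. The first term extends to $V\rtimes P$, so
\[
\delta(\partial Q)=\varphi_*e\cup\mathbf x .
\]
Thus $\partial Q$ has second symbol $\varphi_*e$. By Lemma \ref{symbols} applied to $\beta+\partial Q$, the image of $b$ in $H^3(P\times Z,\mu_4)$ is inflated from $\bar P\times Z$.

The map $H^3(P,\F_2)\to H^3(P\times Z,\mu_4)$ has a left inverse which is natural in $P$. Indeed, the target is $H^3(P,R\Gamma(Z,\mu_4))$ with $P$ acting trivially. Like every complex of abelian groups, $R\Gamma(Z,\mu_4)$ is the sum of its shifted cohomology groups in the derived category, and $H^0(Z,\mu_4)=\F_2$. So $b$ is inflated from $\bar P$, as claimed.

It follows that $I(\beta,\rho)=0$ for such $\beta$, because $I(\cdot,\bar\rho)=0$. Hence the restriction of $I(\cdot,\rho)$ to $\cL$ is a sum of at most $\dim\cL\le g^6$ forms \eqref{moves}, given by pairs $(\gamma_j,v_j)$. If it is nonzero, choose distinct small split primes $q_j$ with Frobenius $\gamma_j$. Lemma \ref{PT}(1) gives a cocycle $x$, trivial at $S$, with $x(\tau_{q_j})=v_j$.

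By Lemma \ref{defect}, we may apply Lemma \ref{close} to $(x,\bar\rho)$ with $T=\{q_j\}$. So we may assume that $x$ has local image of order $2$ at each of its ramified primes, and that those other than the $q_j$ split completely in $M_S$. Since $\rho(\Fr_{q_j})\in\F_2v_j$, the lift $x\rho$ is Scholz. By \eqref{F1} its invariant vanishes on $\cL$. Replace $\rho$ by $x\rho$ and enlarge $S$.

(Step 4) \emph{The quadratic term.} Let $\beta$ be arbitrary and put $\vartheta=\vartheta_\beta$. Let $x=\sum_{j=1}^r x_j$, where $x_j=x_{\pi_j,v_j}$ and the $\pi_j$ have trivial type and lie above distinct primes $q_j$. These primes split completely in $M_S$, so $\rho$ is trivial at them. With $T=\{q_j\}$, we claim that
\begin{multline}\label{F2}
I_T(\beta,x\rho)-I(\beta,\rho)=\sum_jI_{\{q_j\}}(\delta\beta,(x_j,\rho))\\
+\sum_{j<k}\sum_{\sigma\in\Delta}\lk(\pi_j,\pi_k;\sigma)\,\vartheta(\sigma)(\sigma v_j,v_k).
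\end{multline}
In $H^3(V^r\rtimes P,V^r;\F_2)$, the pullback of $\delta\beta$ along the sum of the coordinates $\mathbf x_j$ equals
\[
\sum_j\delta\beta(\mathbf x_j)+\sum_{j<k}\vartheta\cup\mathbf x_j\cup\mathbf x_k .
\]
Indeed, the difference has first symbol zero, and it restricts to zero on each of the $r$ subgroups $V\rtimes P$. So its second symbol vanishes, it is inflated from $P$, and it is zero.

It remains to evaluate $\vartheta\cup x_j\cup x_k$. Let $\tilde V=V^*\oplus V$, with the action
\[
\sigma(\ell,v)=\bigl(\sigma\ell+\vartheta(\sigma)(\sigma v,\cdot),\ \sigma v\bigr).
\]
The corestriction of $k_{\pi_j}\cdot(0,v_j)$ is represented by a cocycle $(z,x_j):\Gamma\to\tilde V$, and $dz=\vartheta\cup x_j$. Take $\xi=z\cup x_k$. At each place outside $T$ it factors through $C_\nu$, so the local term is zero. By \eqref{cor}, $z$ is unramified at every prime of $T$. The only contribution is therefore $\langle z(\Fr_{q_k}),v_k\rangle$. By \eqref{cor} again, this is the sum over $\sigma$ in \eqref{F2}.

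(Step 5) \emph{Conclusion.} Run the proof of Lemma \ref{close} with $T=\emptyset$. This time include in the colour of $\pi$ the values $I_{\{q\}}(\delta\beta,(x_{\pi,v},\rho))$, for $v\in V$ and for $\beta$ in a basis. There are $\exp(g^{O(1)})$ colours.

The solutions $a$ of the equations $w_k=0$ form a nonempty affine space, and each is realized by a Scholz lift $x\rho$. By \eqref{F2}, $I(\beta,x\rho)$ is an affine function on this space. To find a common zero, it suffices to show that each of these functions which is constant is zero.

If the function is constant, its linear part is a combination of the linear parts of the $w_k$. This is the hypothesis of Lemma \ref{LA}. So $\vartheta_\beta$ is the coboundary of an alternating form $\pol Q$, and $\beta+\partial Q\in\cL$. The classes $\beta$ and $\beta+\partial Q$ have the same image in $H^3(P,\F_2)$. By Step 3 and \eqref{F1}, their invariant at $x\rho$ is zero, since the new primes split completely in $M_S$.
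\end{proof}

Propositions \ref{top}, \ref{lift} and \ref{kill} prove Theorem \ref{variant}. Properties (1)--(3) hold because the local lifts chosen at $S$ are kept up to conjugacy, and all new ramification is at split primes.

\subsection{The final estimates}

\begin{proof}[Proof of Theorems \ref{M1} and \ref{M2}]
Let $N$ be the Fitting subgroup of $G$, and let $H\le G$ be minimal with $NH=G$. Then $H\cap N\subset\Phi(H)$. By Gasch\"utz's theorem, $H$ has the same Fitting length as $H/(H\cap N)\cong G/N$, namely $h-1$. Moreover $G$ is a quotient of $N\rtimes H$.

Keep $g$ fixed. By induction on the Fitting length we construct a surjective Scholz homomorphism onto $G$ with vanishing invariant. We start from the trivial group, with $S$ consisting of $\infty$ and the primes dividing $2g$.

Suppose that $\rho_0:\Gamma\to H$ has been constructed, with fixed field $K$, and let $S_0$ be the current set $S$. Apply Theorem \ref{variant} to the Sylow subgroups $N_p$ of $N$ in turn, always starting from $\rho_0$. Each time, let $F_0$ be the compositum of $K$ and the fields already obtained.

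The resulting lifts combine to a homomorphism $\Gamma\to N\rtimes H$. It is surjective because the $N_p$ have coprime orders, and it is Scholz by (1)--(3). Its invariant vanishes because the kernel of $N\rtimes H\to N_2\rtimes H$ has odd order. Its composite with $N\rtimes H\to G$ has the same three properties.

The passage from $H$ to $G$ takes $O(\log g)$ rounds. In case (U), each round multiplies $\|S\|$ by at most $g^{O(1)}$. At the end, $\|S\|\le g^{O(h\log g)}$.

Under GRH, use case (R) with the same $X$ throughout the passage from $H$ to $G$. This is allowed, since only polynomially many primes are adjoined to $S_0$, and each field $M$ is a $p$-extension of $K(\mu_p)$. The whole passage multiplies $\|S\|$ by at most $g^{O(1)}$. At the end, $\|S\|\le g^{O(h)}$.

Both theorems now follow from \eqref{disc}.
\end{proof}

\section{Small Primes with Prescribed Residue Symbols}\label{S4}

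It remains to prove Theorem \ref{supply}. We use the following forms of Chebotarev's theorem, in which $c$ is an absolute constant.

\begin{itemize}
\item[(C1)] Each conjugacy class of $\Gal(M/\Q)$ is the Frobenius class of an unramified prime $q\le|d_M|^c$ \cite{LMO}. Under GRH one can take $q\ll(\log|d_M|)^2$ \cite{LO}.
\item[(C2)] Let $E/F$ be abelian with conductor dividing $\mathfrak f$. Put $n=[F:\Q]$ and $\mathcal D=2|d_F|\,\Nm\mathfrak f\,n^n$. If $X\ge\mathcal D^c$, each element of $\Gal(E/F)$ is the Frobenius of at least $X/(\mathcal D^c\log X)$ primes of degree one and norm at most $X$ \cite[Theorem 3.1]{TZ}.
\item[(C3)] Under GRH, the number of primes of $F$ of norm at most $X$ with a given Frobenius in an abelian extension $E/F$ is \cite{LO,Se}
\[
[E:F]^{-1}\Bigl(\mathrm{Li}\,X+O\bigl(X^{1/2}(\log|d_E|+[E:\Q]\log X)\bigr)\Bigr).
\]
\end{itemize}

\subsection{Counting primes}

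\begin{lemma}\label{count}
Let $0<\delta<1$, with $\delta^{-1}$ polynomial. If $A$ is large enough, then each element of $\cA_S$ is the Frobenius of primes of $M$ above at least $X^{1-\delta/2}$ small split primes outside $S$.
\end{lemma}

\begin{proof}
Put $E=FM_S$. Since $p\nmid[F:M]$, we have $\Gal(E/F)=\cA_S$. The conductor of $E/F$ divides $p^2\prod_{q\in S}q$, because the extension has exponent $p$ (compare \cite[Lemma 2.7]{Wa}). By \eqref{disc}, $\log\mathcal D\le g^{O(1)}\|S\|$. In case (U) the lemma follows from (C2).

In case (R), put $K_1=K(\mu_p)$. By Kummer theory, the maximal pro-$p$ extension of $K_1$ unramified outside $S$ has a Galois group with at most
\[
\log_2|\mathrm{Cl}(K_1)|+[K_1:\Q]\,|S|\le g^{O(1)}\|S_0\|
\]
generators. The field $M$ corresponds to a subgroup of polynomial index. Schreier's inequality gives $\log[E:\Q]\le g^{O(1)}\|S_0\|$. Also $\|S\|\le g^{O(1)}\log X$. Now apply (C3) and \eqref{disc}, and discard the primes of degree greater than one and those above $S$.
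\end{proof}

Together with (C1), this proves Theorem \ref{supply}(1).

\subsection{The bilinear estimate}

We now prove Theorem \ref{supply}(2). Put $m=[M:\Q]$. In both cases there is a polynomial integer $B\ge m$, independent of $A$, with $|d_M|\le X^B$. Put $k=6B$ and $\delta=1/(8k)$.

Apply Lemma \ref{count}, and assign to each type its most frequent colour. For large $A$ we obtain sets $\cQ_1,\dots,\cQ_r$ of prime elements of the required types and colours, with $|\cQ_j|\ge X^{1-\delta}$. After thinning, we may assume that all their members lie above distinct small primes.

Detect the conditions on the symbols by additive characters of $\F_p$. There are at most $p^{mr^2}$ characters, and the trivial one contributes $\prod|\cQ_j|$. A nontrivial character involves the symbols between some two of the sets, say $\cQ$ and $\cQ'$. Fix the other variables. It suffices to prove that
\begin{equation}\label{bil}
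\sum_{\pi\in\cQ}|\Sigma_\pi|\ll kX^{-\delta}|\cQ||\cQ'|,\qquad
\Sigma_\pi=\sum_{\pi'\in\cQ'}f(\pi')\psi_\pi(\fq'),
\end{equation}
for all $|f|\le1$. Indeed, $kX^{-\delta}p^{mr^2}$ is as small as we wish when $A$ is large.

Here $\psi_\pi$ is the Hecke character of $M$ attached by Kummer theory to $\prod_\sigma(\sigma\pi)^{e_\sigma}$, for fixed $e_\sigma\in\F_p$ which are not all zero. Its conductor is a nontrivial divisor of the rational prime below $\pi$. So for $\pi\ne\pi_1$, the character $\psi_\pi\bar\psi_{\pi_1}$ is primitive and nontrivial, and its conductor has norm at most $X^{2m}$.

Put $Y=X^k$. Mellin inversion and the convexity bound on the line $\Re s=1/2$ give, for $\pi\neq\pi_1$,
\[
\Bigl|\sum_\fa\psi_\pi\bar\psi_{\pi_1}(\fa)e^{-\Nm\fa/Y}\Bigr|
\le\bigl((cm)^m|d_M|X^{2m}Y\bigr)^{1/2}\le X^{5B}.
\]
As $|\cQ|\le X$, the sum of these terms over $\pi_1$ is at most $Y$. For the diagonal term we use
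\[
\sum_\fa e^{-\Nm\fa/Y}\le Y^{1+1/(2k)}\zeta_M\bigl(1+\tfrac1{2k}\bigr)\le(2k+1)^mX^{k+1/2}.
\]
Write $\Sigma_\pi^k=\sum_{\Nm\fa\le Y}c_\fa\psi_\pi(\fa)$, so that $\sum|c_\fa|^2\le k!\,|\cQ'|^k$. By duality, the last two estimates give
\[
\sum_{\pi\in\cQ}|\Sigma_\pi|^{2k}\ll(2k+1)^mX^{k+1/2}\,k!\,|\cQ'|^k .
\]
By H\"older's inequality and the bounds $|\cQ|,|\cQ'|\ge X^{1-\delta}$,
\[
\frac1{|\cQ||\cQ'|}\sum_{\pi\in\cQ}|\Sigma_\pi|\ll k\,X^{\frac\delta2+\frac1{4k}-\frac{1-\delta}{2k}}\le kX^{-\delta}.
\]
This is \eqref{bil}, and Theorem \ref{supply} follows. \qed

\end{document}
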